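# The removal lemma for ordered binary matrices is doubly exponential

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\mathcal F$ be a family of binary matrices with at most $k$ rows and $k$ columns. We prove that a binary matrix that is $\varepsilon$-far from being $\mathcal F$-free contains some member of $\mathcal F$ with density at least $1/\exp\exp(\varepsilon^{-1+1/(2k+3)})$. Conversely, for every large $k$ there is a single $k\times k$ pattern for which this density can be as small as $1/\exp\exp(\varepsilon^{-1+C/k})$, where $C$ is an absolute constant. The previous bounds on the inverse density were of wowzer type from above and $\exp(\Omega(\varepsilon^{-1/2}))$ from below.

## 1. Introduction

All matrices are binary, with ordered rows and columns. A *copy* of $A$ in $M$ is a submatrix of $M$ equal to $A$, with both orders preserved. An $n\times n$ matrix is *$\varepsilon$-far from $\mathcal F$-free* if at least $\varepsilon n^2$ entries must be changed to obtain a matrix with no copy of any member of $\mathcal F$.

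For a finite family $\mathcal F$, let $\delta_{\mathcal F}(\varepsilon)$ be the largest $\delta\le1$ with the following property: for all $n$, every $n\times n$ matrix that is $\varepsilon$-far from $\mathcal F$-free has at least $\delta n^{s+t}$ copies of some $s\times t$ member of $\mathcal F$.

### Previous results

Alon, Fischer and Newman [3] proved that $1/\delta_{\mathcal F}(\varepsilon)$ is polynomial in $1/\varepsilon$ if $\mathcal F$ is closed under row and column permutations. Alon and Ben-Eliezer [1] showed that closure under row permutations suffices. For arbitrary patterns, they obtained a polynomial bound under the stronger assumption that the matrix contains $\varepsilon n^2$ disjoint copies. The general polynomial bound was left open; see [1, Problem 1.4] and [6, Conjecture 4.5].

To my knowledge, the best general bounds were the following.

* **Upper bound.** Alon, Ben-Eliezer and Fischer [2] proved that $\delta_{\mathcal F}(\varepsilon)>0$. Their bound on $1/\delta_{\mathcal F}$ is at least of wowzer (iterated tower) type. They asked for a better bound for binary matrices, ideally polynomial, and noted that even an exponential bound would be interesting.
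* **Lower bound.** In September 2026, OpenAI [7] disproved the polynomial bound with a $66\times66$ pattern. Wang [8] then gave a $4\times4$ pattern with $1/\delta(\varepsilon)\ge\exp(\Omega(\varepsilon^{-1/2}))$.

### New results

We improve both bounds, to matching form.

**Theorem 1.** Let $k\ge2$, let $\varepsilon>0$ be sufficiently small in terms of $k$, and put
$$\delta=1/\exp\exp\big(\varepsilon^{-1+1/(2k+3)}\big).$$
Every $n\times n$ binary matrix $M$ can be changed in fewer than $\varepsilon n^2$ entries into a matrix $M'$ such that every $s\times t$ submatrix of $M'$ with $s,t\le k$ has at least $\delta n^{s+t}$ copies in $M$.

In particular, $\delta_{\mathcal F}(\varepsilon)\ge\delta$ for every family $\mathcal F$ of matrices with at most $k$ rows and $k$ columns.

**Theorem 2.** There is an absolute constant $C$ such that for every sufficiently large $k$ there is a $k\times k$ binary matrix $H$ with the following property. Let $\varepsilon>0$ be sufficiently small and put
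$$\delta=1/\exp\exp\big(\varepsilon^{-1+C/k}\big).$$
For all sufficiently large $n$ there is an $n\times n$ binary matrix that is $\varepsilon$-far from $H$-free, although some set of at most $\delta n^2$ entries meets all its copies of $H$. In particular, it has at most $\delta n^{2k}$ copies of $H$.

Thus, for large $k$, the worst case over patterns of size at most $k$ is
$$1/\delta(\varepsilon)=\exp\exp\big(\varepsilon^{-1+\Theta(1/k)}\big),$$
both for single patterns and for families. Theorem 1 removes the symmetry hypothesis from the removal lemma of [1], and Theorem 2 shows that the resulting loss is necessary. It also rules out the exponential bound asked about in [2]. The constant $C$ is large and has not been optimized.

### Borrowed ideas and standard facts

Lemma 3 is a two-parameter version of the clustering lemma of [3]. The search for intervals in which classes are interwoven comes from [2].

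The lower bound uses three ideas of [7], as presented in [8]: nesting the rows along a tree, forcing entries level by level, and using auxiliary rows and columns so that one pattern imposes many rules. In those constructions the number of nodes doubles at each level. Here it is squared, and the main work is to do this in a way that survives deletions. For that purpose we use random self-reduction as in [4] and pairwise independent sampling as in [5].

A set of columns is *shattered* if every 0/1 pattern on it occurs in some row. Shattered sets of rows are defined symmetrically. We use two standard facts.

* (Sauer–Shelah.) If no $d$ columns are shattered, then the rows show at most $(v+1)^{d-1}$ patterns on any $v$ columns.
* (Duality.) If some $2^d$ rows are shattered, then some $d$ columns are shattered.

## 2. Proof of Theorem 1

Fix $k\ge2$. Write $d(x,x')$ for the Hamming distance between two rows, or two columns, of $M$.

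### 2.1 Clustering

**Lemma 3.** Let $0<\eta\le\gamma$, with $\gamma$ sufficiently small in terms of $k$. Then one of the following holds.

1. All but at most $\eta n$ rows of $M$ can be partitioned into at most $\gamma^{-2k}$ classes of diameter at most $\gamma n$.
2. Every $s\times t$ binary matrix with $s,t\le k$ has at least $\eta^{5k^2}n^{s+t}$ copies in $M$.

The same holds for columns.

*Proof.* Put $r=\lfloor\gamma^{-2k}\rfloor$, $u=\lceil4r/\eta\rceil$ and $v=\lceil2\gamma^{-1}\ln(4r^2)\rceil$. If (1) fails, then any $r$ balls of radius $\gamma n/2$ miss more than $\eta n$ rows.

Sample rows independently and uniformly. The expected time needed to collect $r$ rows at pairwise distance greater than $\gamma n/2$ is at most $r/\eta$. So $u$ samples contain such rows with probability at least $3/4$. Given these rows, $v$ random columns distinguish all of them with probability at least $3/4$.

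Suppose both events occur. Since $v^{2k-1}=o(r)$ as $\gamma\to0$, we can split the $r$ rows into $kv^k$ consecutive groups, each of size greater than $(v+1)^{k-1}$. Each group shatters some $k$ sampled columns. Hence $k$ groups shatter the same $k$ columns, and by choosing one row from each of them we obtain any desired $k\times k$ matrix.

Thus any given $s\times t$ matrix occurs in the sample with probability at least $1/2$. A fixed copy is sampled with probability at most $(u/n)^s(v/n)^t$. As $2u^kv^k\le\eta^{-5k^2}$, (2) follows. ∎

We prove Theorem 1 with at most $46\varepsilon n^2$ changes and with
$$\ln\ln(1/\delta)=O_k\big(\varepsilon^{-1+1/(2k+2)}\ln^2(1/\varepsilon)\big).\tag{1}$$
Replacing $\varepsilon$ by $\varepsilon/47$ then gives the theorem. Set
$$\beta=\varepsilon^{1/(2k+2)},\qquad B=\frac\beta\varepsilon\Big(1+2k\ln\frac1\varepsilon\Big),\qquad h=\Big\lceil100B\ln\frac B\varepsilon\Big\rceil,\qquad \zeta=\frac1{4k^2},$$
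$$m_1=\lceil\varepsilon^{-3k^2}\rceil,\qquad m_{j+1}=m_j^{8k^2+8k+7},\qquad m_*=m_{2h+1},\qquad \delta=m_*^{-5k^2}.$$
This $\delta$ satisfies (1).

If $n<m_*$, we can take $M'=M$. We can also do so if an application of Lemma 3 with $\eta\ge1/m_*$ gives the second alternative. So assume that $n\ge m_*$ and that the first alternative always holds.

### 2.2 A potential function

Apply Lemma 3 to the rows with $(\gamma,\eta)=(\beta,\varepsilon)$, and call the classes *colours*. Apply it again with $(\gamma,\eta)=(\varepsilon,\varepsilon)$, and call the classes *shades*. Discard the at most $2\varepsilon n$ rows that lack a colour or a shade. Do the same for the columns. Discarding is only bookkeeping: it changes neither $M$ nor the distances.

For a nonempty set $Q$ of remaining rows, let $p_Q(a)$ be the fraction of $Q$ lying in the class $a$. Define
$$\varphi(Q)=\varepsilon^{-1/2}\sum_{\text{colours }a}\sqrt{p_Q(a)}+\frac\beta\varepsilon\sum_{\text{shades }a}p_Q(a)\ln\frac1{p_Q(a)},\qquad \Psi(Q)=|Q|\varphi(Q),$$
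and put $\Psi(\emptyset)=0$. Since $\varepsilon^{-1/2}\beta^{-k}=\beta/\varepsilon$, we have $1\le\varphi\le B$. By concavity, $\Psi$ is superadditive on disjoint sets. In particular, discarding rows does not increase it.

Let $\emptyset\ne J\subseteq Q$. A class $a$ is *deficient* in $J$ if $p_J(a)<p_Q(a)/2$. Call $J$ *good* for $Q$ if the deficient colours have total $p_Q$-mass at most $\varepsilon$ and the deficient shades have total $p_Q$-mass at most $\varepsilon/\beta$.

**Lemma 4.** If $Q$ is partitioned into nonempty parts $J$, and the good parts cover less than half of $Q$, then $\sum_J\Psi(J)\le\Psi(Q)-|Q|/50$.

*Proof.* Let $p>0$. The tangent to $\sqrt t$ at $p$ exceeds $\sqrt t$ by $(\sqrt p-\sqrt t)^2/(2\sqrt p)$. The tangent to $t\ln(1/t)$ at $p$ exceeds that function by $t\ln(t/p)-t+p$. Both gaps are nonnegative. For $t\le p/2$ they are at least $\sqrt p/25$ and $p/25$, respectively.

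Regard $\varphi$ as a function of the proportions of the classes that meet $Q$. Using $\sum\sqrt{p(a)}\ge\sqrt{\sum p(a)}$, we see that if $J$ is not good, then $\varphi(J)$ lies at least $1/25$ below the tangent plane at $p_Q$. Now average over $J$ with weights $|J|/|Q|$. The tangent plane averages to $\varphi(Q)$, and the lemma follows. ∎

### 2.3 Choosing representatives

We perform steps $j=1,\dots,2h$, treating rows at odd steps and columns at even steps. On each side we keep a collection of *active* sets. Initially there is one, consisting of all remaining rows or columns. Some sets will become *finished*, and most of their elements $x$ will then be *matched* to representatives $x^*$.

Before step $j$, each side has at most $m_j$ active sets, and its active and finished sets lie in pairwise disjoint intervals. We describe a row step; column steps are symmetric. Put $m=m_j$ and $N=m^{8k^2+4}$.

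**(a)** Apply Lemma 3 with $\gamma=\eta=m^{-4}$. Call the at most $m^{8k}$ classes *types*. Discard the active rows that have no type.

**(b)** Cut $[n]$ into $N$ intervals of length at most $2n/N$. This cuts the active sets into at most $m+N\le2N$ *pieces*. From each piece, discard the rows of every type that has fewer than $n/m_{j+1}$ rows in that piece. This discards at most $2Nm^{8k}n/m_{j+1}=2m^{-3}n$ rows.

**(c)** For each active set and each sequence of $k$ types, consider the pieces of that set which contain all these types. If there are fewer than $k$ such pieces, discard them. All these decisions are made simultaneously. This discards at most $m\cdot m^{8k^2}\cdot k\cdot2n/N=2km^{-3}n$ rows.

**(d)** Let $Q^0$ be an active set as it was at the start of the step, and let $Q$ be what remains of it. If $Q$ is empty, drop it. If the pieces that are good for $Q$ cover less than half of $Q$, replace $Q$ by its nonempty pieces, which become active. Otherwise declare $Q^0$ finished and proceed as follows.

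Let $c_Q(x)$ be the number of already matched columns $y$ with $M(x,y)\ne M(x,y^*)$. Choose a good piece $J$ on which the average of $c_Q$ is at most twice its average on $Q$. For each colour or shade $a$ that meets $J$, choose $x_a\in J\cap a$ minimizing $c_Q$. These rows are the *references* of $Q^0$.

Let $x\in Q$. If its shade $a$ is not deficient in $J$, put $x^*=x_a$. Otherwise, if its colour $a'$ is not deficient, put $x^*=x_{a'}$. Otherwise discard $x$. At most $\varepsilon|Q|$ rows are discarded in this way. Summing over the matched rows of $Q$, we get
$$\sum d(x,x^*)\le|Q|\cdot\varepsilon n+\frac\varepsilon\beta|Q|\cdot\beta n=2\varepsilon n|Q|,\tag{2}$$
$$\sum c_Q(x^*)\le2|Q|\sum_ap_J(a)c_Q(x_a)\le\frac{4|Q|}{|J|}\sum_{x\in J}c_Q(x)\le8\sum_{x\in Q}c_Q(x).\tag{3}$$
Here $a$ ranges over the colours and shades that meet $J$.

For every sequence $(x_1,\dots,x_k)$ of references, with repetitions allowed, choose *witness sets* $X_1<\dots<X_k$ inside $Q^0$ such that $X_l$ consists of at least $n/m_{j+1}$ rows of the type of $x_l$. We call $x_l$ the reference of $X_l$. These sets exist because $J$ survived (c), so after (b) at least $k$ pieces of $Q^0$ contained all the required types. The whole step creates at most $m\cdot k(2\varepsilon^{-2k})^k\le m^2$ witness sets.

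**(e)** For each new witness set $X$, with reference $x$, discard every active column $y$ such that $M(x',y)\ne M(x,y)$ for more than $\zeta|X|$ rows $x'\in X$. Types have diameter at most $m^{-4}n$. By Markov's inequality, at most $m^2\cdot m^{-4}n/\zeta$ columns are discarded.

This completes the step. There are now at most $2N\le m_{j+1}$ active row sets, and the interval property is preserved.

### 2.4 The new matrix is close to $M$

Parts (a), (b), (c) and (e) discard at most $n/m_j$ rows and columns in step $j$, hence at most $\varepsilon n$ in total.

Let $\Psi_l$ and $a_l$ be the total potential and the total size of the active row sets after the $l$-th row step. Lemma 4 gives
$$\Psi_l\le\Psi_{l-1}-a_l/50\le\Psi_{l-1}-\Psi_l/(50B).$$
Therefore $a_h\le\Psi_h\le Bn\,(1+1/(50B))^{-h}\le\varepsilon n$. Including the initial discards and those in (d), at most $5\varepsilon n$ rows are unmatched. The same holds for columns.

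Partition all the rows into intervals, each containing exactly one finished set. For each unmatched row $x$, let $x^*$ be any reference of the finished set in its interval. Do the same for the columns, and define
$$M'(x,y)=M(x^*,y^*).$$

At most $10\varepsilon n^2$ entries have an unmatched row or column. Next consider entries $(x,y)$ with both matched, where $y$ was matched before $x$. If $M'(x,y)\ne M(x,y)$, then
$$M(x,y)\ne M(x^*,y)\qquad\text{or}\qquad M(x^*,y)\ne M(x^*,y^*).$$
By (2), the first case accounts for at most $2\varepsilon n^2$ entries. By (3), the disjointness of the sets $Q$, and the column version of (2), the second case accounts for at most
$$8\sum_Q\sum_{x\in Q}c_Q(x)\le8\sum_{y\text{ matched}}d(y,y^*)\le16\varepsilon n^2$$
entries. The entries for which $x$ was matched first are symmetric. So $M$ and $M'$ differ in at most $46\varepsilon n^2$ entries.

### 2.5 Small submatrices of $M'$ are frequent in $M$

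Let $X$ be a row witness set with reference $x$, and let $Y$ be a column witness set with reference $y$. We claim that all but a $2\zeta$-fraction of the entries of $M$ on $X\times Y$ equal $M(x,y)$.

By symmetry, assume that $X$ was created first and that $Y$ was created at step $j$. The column $y$ was still active at step $j$, so it survived (e) for $X$. Hence it has the value $M(x,y)$ on all but at most $\zeta|X|$ rows of $X$. Every $y'\in Y$ satisfies
$$d(y,y')\le m_j^{-4}n\le\zeta n/m_j\le\zeta|X|.$$
This proves the claim.

Now let $A$ be the submatrix of $M'$ on rows $x_1<\dots<x_s$ and columns $y_1<\dots<y_t$, where $s,t\le k$. There are witness sets $X_1<\dots<X_s$ with references $x_1^*,\dots,x_s^*$. Indeed, for the rows in one interval we extend their sequence of references to length $k$ and use (d), and sets from different intervals are automatically in the right order. Choose $Y_1<\dots<Y_t$ in the same way.

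A random choice of one row from each $X_l$ and one column from each $Y_l$ gives a copy of $A$ in $M$ with probability at least $1-2\zeta k^2=1/2$. So $M$ has at least $\frac12(n/m_*)^{s+t}\ge\delta n^{s+t}$ copies of $A$. This proves Theorem 1. ∎

## 3. A construction with marked rows and columns

A *marked matrix* is a binary matrix whose rows and columns carry marks. An *image* of one matrix in another is a pair of weakly increasing maps, on rows and on columns, that preserves entries, and also marks if they are present. It is a *copy* if both maps are injective.

We consider matrices whose rows and columns are divided into *levels* $0,\dots,h$. Levels need not be intervals. The *weight* of a row is the reciprocal of the number of rows in its level, and similarly for columns. An image is *local* if all its rows and columns lie in levels $i$ and $i+1$ for some $i$.

**Proposition 5.** There are constants $d$ and $c_0>0$, a finite set of marks, and a finite family $\mathcal B$ of marked matrices such that for every $h\ge1$ there is a marked matrix $W$ with levels $0,\dots,h$ and the following properties.

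* **(A)** No $d$ rows and no $d$ columns of $W$ are shattered.
* **(B)** There is a set $Z$ of entries that meets every local image in $W$ of every member of $\mathcal B$. It has at most one entry in each row, and it lies in columns of weight at most $2^{-2^h}$.
* **(C)** Let $W'$ be obtained from $W$ by deleting rows and columns of total weight at most $c_0$ and then rewriting all remaining entries arbitrarily. Then $W'$ contains a local copy of a member of $\mathcal B$.

The idea is as follows. Rows and columns are arranged in nested blocks. Avoiding $\mathcal B$ forces the entries of $W'$ to give names to the blocks of level $i+1$, expressed in terms of level $i$, and different blocks must get different names. There are exactly as many names as blocks, so almost all names are used. Further rules force the entries at level $i+1$ to record arithmetic relations between the names. This lets the argument repeat with the number of blocks squared.

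### 3.1 Fields, a tree, and curves

We use the classical quadratic Artin–Schreier tower. Let $K_0$ be the field of order $q_0=2^{16}$, and fix $\theta_0\in K_0$ of absolute trace $1$. Define
$$K_{i+1}=K_i(\xi_i),\qquad \xi_i^2+\xi_i=\theta_i,\qquad \theta_{i+1}=\theta_i\xi_i.$$
The image of $\wp(s)=s^2+s$ on $K_i$ is the set of elements of absolute trace $0$. So if $\theta_i$ has trace $1$, the extension is quadratic. The relative trace of $\theta_{i+1}$ is then $\theta_i$, so its absolute trace is again $1$. Thus $q_i:=|K_i|=2^{2^{i+4}}$.

We identify $K_{i+1}$ with $K_i^2$ by $a+b\xi_i\leftrightarrow(a,b)$. The set of *labels* at level $i$ is $\Lambda_i=K_i^{16}$. Every element of $\Lambda_{i+1}$ is uniquely of the form $u+\xi_it$ with $u,t\in\Lambda_i$, and we call it a *child* of $u$.

A relation among labels is *Diophantine* if it is defined, for all $i$, by one finite system of polynomial equations over $\mathbb F_2$ in the coordinates of the labels, in $\theta_i$, and in existentially quantified elements of $K_i$. These relations are closed under conjunction and existential quantification. Since
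$$(a+b\xi_i)(a'+b'\xi_i)=(aa'+\theta_ibb')+(ab'+a'b+bb')\xi_i,$$
we may also use equations over $K_{i+1}$ and $K_{i+2}$, including the constants $\xi_i$ and $\theta_{i+1}$. The condition $z\ne z'$ is expressed by saying that $z-z'$ has an inverse.

**Lemma 6.** The set $T_i=(K_i\setminus\{0\})\cup(\xi_i+K_i)$ is a rooted tree with root $1$ and parent map $\wp$. Its leaves are the elements of $\xi_i+K_i$. Every other node has exactly two children, of the form $s'$ and $s'+1$.

*Proof.* The kernel of $\wp$ is $\{0,1\}$, and $\wp(\xi_i+a)=\theta_i+\wp(a)$ has trace $1$ for $a\in K_i$. So $\wp$ maps $T_i\setminus\{1\}$ into $K_i\setminus\{0\}$. A nonzero $s\in K_i$ has two preimages. They lie in $K_i\setminus\{0,1\}$ if $s$ has trace $0$, and in $\xi_i+K_i$ otherwise.

Finally, $\ell=\log_2q_i$ is a power of two. Writing $F$ for the squaring map, we get $\wp^\ell=(F+\mathrm{id})^\ell=F^\ell+\mathrm{id}=0$ on $K_i$. Hence iterating $\wp$ from any node reaches $1$. ∎

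Put $E=K_{i+2}$ and identify $\Lambda_i$ with $E^4$. For $u=(a_0,a_1,a_2,a_3)$, let
$$P_u(z)=a_0+a_1z+a_2z^2+a_3z^3.$$
For a label $v$, let $z(v)$ and $w(v)$ be its first two $E$-coordinates. Let $\pi:E=K_{i+1}^2\to K_{i+1}$ be the first projection. For $s\in K_{i+1}$ define
$$N(u)=\{v\in\Lambda_i:w(v)=P_u(z(v))\},\qquad N(u,s)=\{v\in N(u):\pi(a_3z(v)+a_2)=s\}.$$
For fixed $u$, the sets $N(u,s)$ are pairwise disjoint. Four members of $N(u)$ with distinct $z$-values determine $u$.

**Lemma 7.** Let $V\subseteq\Lambda_i$ have density at least $1/2$. For all but at most a $4/q_i$-fraction of the labels $u$, the set $V$ meets $N(u,s)$ for every $s\in T_i$.

*Proof.* Write $q=q_i$ and $V'=\{(z(v),w(v)):v\in V\}$, so that $|V'|\ge q^8/2$. Fix $s$ and choose $u$ uniformly. For $z\in E$, consider the event
$$\pi(a_3z+a_2)=s\quad\text{and}\quad(z,P_u(z))\in V'.$$
For $z\ne z'$, the four values $a_3z+a_2$, $a_3z'+a_2$, $P_u(z)$, $P_u(z')$ determine $u$, so they are uniform on $E^4$. The events are therefore pairwise independent. Their probabilities sum to $|V'|/q^6\ge q^2/2$. By Chebyshev's inequality, the probability that none occurs is at most $2/q^2$. Take a union bound over the fewer than $2q$ nodes $s$. ∎

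### 3.2 The matrix $W$

The four *elementary equations* $e(X,Y,Z)$ are $X+Y=Z$, $XY=Z$, $X=1$ and $X=\theta_i$. The *tables* are the following relations between $g,g'\in\Lambda_i=K_i^{16}$:

* **(T1)** $g'_1=g_j$, one table for each $j\in[16]$;
* **(T2)** $g'_2=g_1+g_2$;
* **(T3)** $e(g_1+g'_1,\,g_2+g'_2,\,g_3+g'_3)$, one table for each elementary equation $e$;
* **(T4)** $g'\in N(g)$.

The *roles* are $L$, $R$, sixteen *counters* indexed by $j\in[16]$, and one role for each table. Let $p$ be the number of roles.

The matrix $W$ has one row $(i,\lambda,\rho)$ for each level $0\le i\le h$, label $\lambda\in\Lambda_i$ and role $\rho$. The *block* of $(i,\lambda)$ is the following interval, defined recursively. It consists of

1. the row $(i,\lambda,L)$;
2. the rows $(i,\lambda,\rho)$ with $\rho\ne L,R$;
3. if $i<h$, the blocks of the children of $\lambda$, in any order;
4. the row $(i,\lambda,R)$.

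The $p$ rows $(i,\lambda,\rho)$ are the *own rows* of this block. The level-0 blocks are placed one after another. Columns are indexed and ordered in the same way.

The mark of a row or column records its role, its level modulo 3, and whether its level is $h$. At level $0$ it also records the label. The set of possible marks is finite and independent of $h$.

The following entries are $1$, and all others are $0$.

* **Equal levels.** The entry in row $(i,\lambda,\rho)$ and column $(i,\lambda',\rho')$ is $1$ if $L\in\{\rho,\rho'\}$ and $\lambda=\lambda'$. It is also $1$ if $\rho=\rho'$ is the role of a table that holds for $(\lambda,\lambda')$.
* **Consecutive levels.** The entry in row $(i+1,u+\xi_it,\rho)$ and column $(i,v,\text{counter }j)$ is $1$ if $v\in N(u,s)$ for some node $s$ on the path in $T_i$ from the root to the leaf $\xi_i+t_j$, endpoints included. The same holds with rows and columns interchanged.

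**Proof of (A).** First consider the submatrix formed by the rows of one level and role and the columns of one level and role. We show that its shattered sets have bounded size. By duality it suffices to treat one side.

Suppose the levels are equal. The 1s of each row form the common zero set of polynomials of bounded degree in the column label. Associate to each column the vector of all monomials up to that degree, evaluated at its label. In any set with more columns than monomials, one vector is a linear combination of the others. A row with 1s in all the other columns then has a 1 in that column too. So the set is not shattered.

Suppose the levels are consecutive and six counter columns $v$ of the lower level are shattered. Their pairs $(z(v),w(v))$ are distinct. All rows with 1s in the first four columns therefore have the same parent $u$. One such row also has 1s in the last two columns, so these lie in $N(u,s)$ and $N(u,s')$ for two nodes on one path from the root. Among the rows with parent $u$, a 1 at the deeper node forces a 1 at the other. This contradicts shattering.

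Now take any shattered set of columns of $W$. Some row has 1s in all of them, so they lie in three consecutive levels. A subset $Y$ containing at least a $1/(3p)$-fraction of them has a single level and role. By Sauer–Shelah and the cases above, $2^{|Y|}\le1+3p(|Y|+1)^{O(1)}$. So $|Y|$ is bounded. Rows are treated in the same way. ∎

### 3.3 Certifying Diophantine relations

A *test* is a finite conjunction of conditions on row and column variables, some of which may be existentially quantified. The allowed conditions are:

* the mark of a variable belongs to a given set;
* $x\le x'$, for two rows or for two columns;
* the entry $(x,y)$ has a given value.

Variables need not take distinct values. Hence the truth of a test is preserved under images.

A *cell* of level $i$ consists of one row and one column of each role, all of level $i$, such that its $L$-row has 1s in all its columns and its $L$-column has 1s in all its rows. Two cells $C,C'$ *pass a table* if the entry in the row of $C$ and the column of $C'$ having that table's role is $1$.

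In $W$, all members of a cell have the same label, and two cells of the same level pass a table exactly when their labels satisfy it.

Let $W'$ be as in (C). A block is *damaged* if one of its own rows, or own columns, was deleted. A *faithful system* at level $i$ is a set $G\subseteq\Lambda_i$ together with injections $\alpha$ and $\alpha'$ from $G$ to the undamaged row blocks and column blocks of level $i$, respectively, with the following property:

> If $\lambda,\lambda'\in G$ and $W$ has a 1 in row $(i,\lambda,\rho)$ and column $(i,\lambda',\rho')$, then $W'$ has a 1 in the own $\rho$-row of $\alpha(\lambda)$ and the own $\rho'$-column of $\alpha'(\lambda')$.

The block $\alpha(\lambda)$ need not have had the label $\lambda$ in $W$. For $\lambda\in G$, the own rows of $\alpha(\lambda)$ and the own columns of $\alpha'(\lambda)$ form a cell $C_\lambda$ of $W'$. If $(\lambda,\lambda')\in G^2$ satisfies a table, then $(C_\lambda,C_{\lambda'})$ passes it.

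In the next lemma all variables, including the quantified ones, are evaluated at level $i$.

**Lemma 8.** For every Diophantine relation $\Phi$ there is a test $[\Phi]$ on tuples of cells, independent of $i$ and $h$, with the following properties.

* **Soundness.** If cells of $W$ pass $[\Phi]$, then their labels satisfy $\Phi$.
* **Completeness.** Let $G$ be a faithful system at level $i$ of density at least $1-1/200$. There is a set $G'\subseteq G$, independent of $\Phi$, with $|G\setminus G'|\le4|\Lambda_i|/q_i$, such that whenever labels $u_1,\dots,u_r\in G'$ satisfy $\Phi$, the cells $C_{u_1},\dots,C_{u_r}$ pass $[\Phi]$ in $W'$.

*Proof.* Let $\Gamma=\{(g_1,g_2):g\in G\}$. Call $a\in K_i$ *popular* if $(a,b)\in\Gamma$ for more than $3q_i/4$ values of $b$. At most a $4/200$-fraction of $K_i$ is unpopular. Let $V$ be the set of labels in $G$ whose sixteen coordinates are all popular. Its density is at least $1-65/200>1/2$. Consequently $V+V=\Lambda_i$.

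*Step 1: sums.* Let $\ell\in\{3,4\}$, and let $a_1,\dots,a_\ell$ be specified coordinates of the labels of given cells. We test the equation $a_1+\dots+a_\ell=0$ as follows. Ask for cells $D_1,\dots,D_\ell$ such that the first coordinate of $D_j$ is $a_j$, checked by (T1), and such that each pair $(D_j,D_{j+1})$ passes (T2), with indices modulo $\ell$.

In $W$, the second coordinates $b_j$ of these cells satisfy $b_{j+1}=a_j+b_j$ cyclically. So $\sum a_j=0$, and the test is sound.

Conversely, suppose the given cells are of the form $C_v$ with $v\in V$, and that $\sum a_j=0$. Choose $b_1$ uniformly and put $b_{j+1}=a_j+b_j$. Each $b_j$ is uniform and each $a_j$ is popular, so $(a_j,b_j)\notin\Gamma$ has probability less than $1/4$. For some choice of $b_1$ all $\ell$ pairs lie in $\Gamma$. This supplies the required cells in $W'$.

*Step 2: a sound test $[\Phi]_0$ that is complete on $V$.* By introducing variables for intermediate results, write $\Phi$ as an existentially quantified system of elementary equations. Here $X=0$ is written as $X+X=X$.

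Represent each variable by two quantified cells. Its value is the sum of their first coordinates. If a variable stands for a coordinate of an input label, impose this by the three-term test of Step 1. For each equation $e(X,Y,Z)$, ask for two further cells that pass the corresponding table (T3). Use the four-term test to require that the sums of their first, second and third coordinates are the values of $X$, $Y$ and $Z$, respectively.

This test is sound. If labels in $V$ satisfy $\Phi$, fix a solution of the system. Since $V+V=\Lambda_i$, all the required pairs of cells can be chosen with labels in $V$. Step 1 then shows that the test is passed.

*Step 3: extending to $G'$.* Let $G'$ consist of the $u\in G$ such that $V$ meets $N(u,s)$ for all $s\in T_i$. Lemma 7 gives the bound on $|G\setminus G'|$. For $u\in G'$, four different nodes $s$ give four labels in $V\cap N(u)$ with distinct $z$-values.

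For each input cell $C_l$, the test $[\Phi]$ asks for four cells $D_{l,1},\dots,D_{l,4}$ such that each pair $(C_l,D_{l,j})$ passes (T4). It then applies $[\Phi']_0$ to all the cells $D_{l,j}$, where $\Phi'$ is the following Diophantine relation on labels $v_{l,j}$:

> For each $l$ the four values $z(v_{l,j})$ are distinct, and there exist $u_1,\dots,u_r$ satisfying $\Phi$ with $v_{l,j}\in N(u_l)$ for all $l,j$.

Completeness follows from the choice of $G'$. Soundness holds because the four labels $v_{l,j}$ determine $u_l$, which must therefore be the label of $C_l$. ∎

### 3.4 The forbidden configurations

In this subsection, cells have level $i$, and $x,x',x_R,x_L$ are rows of level $i+1$. Say that $x$ is *inside* a cell $C$ if it lies after the $L$-row of $C$ and before its $R$-row. Write $x[D,j]$ for the entry of $x$ in the counter-$j$ column of the cell $D$.

A row $x$ *answers to* a tuple of cells $\mathbf C=(C,D_1,\dots,D_{16})$ if $x$ is inside $C$ and $x[D_j,j]=1$ for all $j$. The same notions apply to columns, by transposition.

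A tuple of labels $(u,v_1,\dots,v_{16})$ *names* $u+\xi_it$ if $v_j\in N(u,\xi_i+t_j)$ for all $j$. A path from the root of $T_i$ to a leaf contains only one leaf, so:
$$\text{in }W,\text{ if }x\text{ answers to cells whose labels name }\lambda,\text{ then }x\text{ has label }\lambda.\tag{4}$$

Below, cells are *certified* to satisfy a Diophantine relation $\Phi$ if they pass $[\Phi]$. We forbid the following configurations, together with the column versions of (F1)–(F3).

* **(F0)** A row and a column of level $0$ have entry $0$, although the entry of $W$ determined by their marks is $1$.
* **(F1)** A row $x$ is inside $C$, the cells $(C,D)$ are certified to satisfy the relation $v\in N(u,1)$ on $(u,v)$, and $x[D,j]=0$.
* **(F2)** A row $x$ is inside $C$, with $x[D,j]=1$ and $x[D',j]=x[D'',j]=0$. The cells $(C,D,D',D'')$ are certified to satisfy the following relation on $(u,v,v',v'')$: there are $s\in K_i\setminus\{0\}$ and $s'\in K_{i+1}$ with $\wp(s')=s$ such that
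$$v\in N(u,s),\qquad v'\in N(u,s'),\qquad v''\in N(u,s'+1).$$
* **(F3)** Rows $x$ and $x'$ answer to the same tuple, which is certified to name some label. Moreover $x\le x_R\le x_L\le x'$, where $x_R$ has role $R$ and $x_L$ has role $L$.
* **(F4)** A row of role $\rho$ and a column of role $\rho'$, both of level $i+1$, have entry $0$. They answer to $\mathbf C$ and $\mathbf C'$, respectively. The pair $(\mathbf C,\mathbf C')$ is certified to name labels $\lambda,\lambda'$ for which $W$ has a 1 in row $(i+1,\lambda,\rho)$ and column $(i+1,\lambda',\rho')$.
* **(F5)** An $L$-row and an $L$-column of level $h$ have entry $1$.

All the relations used here are Diophantine. For (F4), this holds because equality and the tables at level $i+1$ are given by fixed polynomial equations over $K_{i+1}$ involving $\theta_{i+1}$.

In (F1)–(F4), replace the requirements "level $i$" and "level $i+1$" by the corresponding residues modulo 3, which are recorded in the marks. We obtain a finite list of tests, independent of $h$. Each test from (F1)–(F4) involves both residues. If its variables lie in two consecutive levels, these levels therefore play the intended parts of $i$ and $i+1$.

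Let $\mathcal B$ consist of all marked matrices that satisfy one of these tests and have no more rows, and no more columns, than that test has variables. This family is finite.

**Proof of (B).** A local image of a member of $\mathcal B$ in $W$ contains one of the configurations. We rule out all but the last.

Configuration (F0) is impossible by definition. In (F1) and (F2), soundness shows that the labels satisfy the stated relations, and $x$ has a label $u+\xi_it$, where $u$ is the label of $C$. The path to $\xi_i+t_j$ contains the root, and it contains a child of each of its non-leaf nodes. So (F1) and (F2) are impossible.

In (F3), (4) shows that $x$ and $x'$ are own rows of one block. Then so are $x_R$ and $x_L$, which is impossible because $L$ precedes $R$. Configuration (F4) contradicts (4) and its column version.

So the image contains (F5). Let $Z$ be the set of entries in row $(h,\lambda,L)$ and column $(h,\lambda,L)$, for $\lambda\in\Lambda_h$. These columns have weight $1/(p|\Lambda_h|)\le2^{-2^h}$. ∎

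**Proof of (C).** Put $c_0=1/(800p)$. Suppose $W'$ has no local copy of a member of $\mathcal B$. Then none of the configurations occurs in $W'$.

Let $\Delta_i$ be the fraction of level-$i$ row blocks that are damaged, plus the corresponding fraction for column blocks. Then $\sum_i\Delta_i\le pc_0=1/800$. We construct faithful systems $G_i$ of density $1-f_i$ such that
$$f_0\le\Delta_0,\qquad f_{i+1}\le f_i+8/q_i+2\Delta_{i+1}.\tag{5}$$
Since $\sum_i8/q_i<1/400$, this keeps $f_i\le1/200$ throughout. In particular $G_h$ is nonempty. A cell $C_\lambda$ of level $h$ then gives (F5), a contradiction.

Let $G_0$ consist of the labels whose row block and column block are both undamaged, each mapped to its own blocks. This system is faithful because (F0) does not occur.

Given $G_i$ with $i<h$, take $G'$ from Lemma 8. Let $U$ consist of the $u\in G'$ such that $G'$ meets $N(u,s)$ for every $s\in T_i$. By Lemma 7, $U$ has density at least $1-f_i-8/q_i$. For $u\in U$ and $s\in T_i$, fix $v(u,s)\in G'\cap N(u,s)$. For $t\in\Lambda_i$, put
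$$\mathbf C(u,t)=\big(C_u,\ C_{v(u,\xi_i+t_1)},\dots,C_{v(u,\xi_i+t_{16})}\big).$$
All these labels lie in $G'$. So every true Diophantine relation among them is certified.

Fix $u\in U$. Let $x$ be a surviving row of level $i+1$ inside $C_u$, and let $j\in[16]$. Since (F1) does not occur, $x[C_{v(u,1)},j]=1$. Since (F2) does not occur, whenever $x[C_{v(u,s)},j]=1$ at a non-leaf node $s$, the same holds at one of its children. So it holds at some leaf. Doing this for each $j$, we see that $x$ answers to $\mathbf C(u,t)$ for at least one $t$.

The block $\alpha(u)$ has $m=|\Lambda_i|$ child blocks. Suppose $e$ of them are damaged. For each undamaged child $Y$, let $S(Y)$ be the set of $t\in\Lambda_i$ such that some own row of $Y$ answers to $\mathbf C(u,t)$. These sets are nonempty. They are also pairwise disjoint. Indeed, if $Y$ precedes $Y'$ and $S(Y)\cap S(Y')\neq\emptyset$, then the $R$-row of $Y$ and the $L$-row of $Y'$ complete a configuration (F3).

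Let $m'$ be the number of these sets that are singletons. Then $m'+2(m-e-m')\le m$, so $m'\ge m-2e$. Whenever $S(Y)=\{t\}$, define $\alpha(u+\xi_it)=Y$. In this case *every* own row of $Y$ answers to $\mathbf C(u,t)$.

Do this for all $u\in U$, and define $\alpha'$ in the same way using columns. Both maps are injective, because they were injective at level $i$. Let $G_{i+1}$ be the set of labels on which both are defined. Each damaged block of level $i+1$ is counted for at most one $u$, so (5) holds.

Finally, let $\lambda=u+\xi_it$ and $\lambda'=u'+\xi_it'$ belong to $G_{i+1}$. The own rows of $\alpha(\lambda)$ answer to $\mathbf C(u,t)$, and the own columns of $\alpha'(\lambda')$ answer to $\mathbf C(u',t')$. The labels indexing these tuples name $\lambda$ and $\lambda'$. Since (F4) does not occur, every entry required by faithfulness is $1$. This completes the induction and the proof of Proposition 5. ∎

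## 4. Proof of Theorem 2

It remains to encode the marks, the locality condition and the family $\mathcal B$ in one unmarked pattern.

### 4.1 The pattern $H$

Write $\mathcal B=\{B_1,\dots,B_s\}$. Let $\kappa$ bound both the total number of rows and the total number of columns of these matrices. With $d$ as in Proposition 5, fix $r\ge3$ such that $2^r>(r+1)^d+r+1$. These are all absolute constants. For large $k$ put
$$D=\lfloor2^{-r-5}k/s\rfloor,\qquad \tau=2^{-r-2}k,\qquad \sigma=2s(2D+\kappa).$$
Then $D\ge2$, $D+\kappa\le k/2$, and
$$\tau>\sigma+r+2s.\tag{6}$$

The rows of $H$ are, in order, the *anchor* rows, $D$ *selector* rows, and the *body* rows, which are the rows of $B_1,\dots,B_s$. The columns are arranged in the same way. The numbers of anchor rows and anchor columns are chosen to make $H$ a $k\times k$ matrix, so both are at least $k/2$.

Give selector row $a$ the *tag* $a$, and give each row of $B_j$ with mark $\omega$ the tag $(j,\omega)$. Tag the non-anchor columns in the same way. Assign distinct anchor columns to the row tags, and distinct anchor rows to the column tags. The entries of $H$ are as follows.

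* The anchor × anchor part is a matrix $S$ in which any $r$ rows show every pattern in at least $\tau$ columns, and any $r$ columns show every pattern in at least $\tau$ rows. For large $k$, a random matrix has this property by Chernoff's inequality and a union bound.
* A non-anchor row has exactly one 1 among the anchor columns, in the column assigned to its tag. Non-anchor columns are treated symmetrically.
* The selector × selector part is the identity matrix.
* The selector × body and body × selector parts consist of 1s.
* The body × body part is block diagonal, with blocks $B_1,\dots,B_s$.

The rows of $S$ are distinct, and so are its columns. Each row and column of $S$ has at least $\tau$ ones. Any two rows have a common 1, so the bipartite graph of the 1s of $S$ is connected.

### 4.2 The host before blowing up

Take $W$ from Proposition 5 and put $b=\lceil(h+1)^{1/D}\rceil$. For $\nu\in\{0,1\}$, the *$\nu$-address* of level $i$ is the $D$-digit base-$b$ expansion of $\lfloor(i+\nu)/2\rfloor$. A set of levels lies within two consecutive levels exactly when, for some $\nu$, all its members have the same $\nu$-address.

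A *mode* is a pair $(j,\nu)\in[s]\times\{0,1\}$. We define a matrix $M_0$. Its *data rows* are the rows of $W$. For each mode $(j,\nu)$ it also has the following *auxiliary rows*:

* one instance of each anchor row of $H$;
* $b$ instances of each selector row, carrying the *values* $0,\dots,b-1$;
* one instance of each body row outside $B_j$.

The anchor instances come first, mode by mode. Next come the selector instances. Then come the instances of rows of $B_1,\dots,B_{j-1}$, for each mode $(j,\nu)$. Then come the data rows, in their order in $W$, and finally the remaining body instances. Within each mode we keep the order of $H$. Columns are defined in the same way.

The entries of $M_0$ are as follows.

* The data × data part is $W$.
* An auxiliary row and an auxiliary column of different modes have entry $0$.
* Within one mode, the entries are those of $H$, except that instances of selector row $a$ and selector column $a$ have entry $1$ only if their values agree.
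* Consider a data row of level $i$ and mark $\omega$, and the auxiliary columns of mode $(j,\nu)$. The row has a 1 in the anchor column assigned to the row tag $(j,\omega)$, if that tag exists. For each $a$, it has a 1 in the instance of selector column $a$ whose value is the $a$-th digit of the $\nu$-address of $i$. Its other entries in this mode are $0$. Data columns are treated symmetrically.

**Lemma 9.**

1. After any rewriting of the data × data entries, every local copy of a member of $\mathcal B$ extends to a copy of $H$ by adding only auxiliary rows and columns.
2. Every image of $H$ in $M_0$ contains a local image of a member of $\mathcal B$ in $W$.

*Proof.* (1) Given a local copy of $B_j$, choose $\nu$ so that its levels have a common $\nu$-address. Add the anchor and body instances of mode $(j,\nu)$, and the selector instances of this mode whose values are the digits of that address.

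(2) Fix an image of $H$. It is injective on the anchor rows and on the anchor columns, because these are distinct.

Three instances of one selector row in one mode never show the pattern $(1,1,0)$: in every column they are either all equal or contain at most one 1. So at most two anchor rows of $H$ map to the instances of any one selector row in any one mode. Hence at most $\sigma$ anchor rows of $H$ map to non-anchor auxiliary rows. The same holds for columns.

Suppose $r$ anchor rows of $H$ map to data rows. On these rows the data columns show at most $(r+1)^d$ patterns, by (A). The anchor columns of $M_0$ show at most $r+1$ patterns, since each is zero or the indicator of a single mark. So some pattern occurs in neither kind of column. At least $\tau$ anchor columns of $H$ show this pattern, and they must all map to non-anchor auxiliary columns. This contradicts $\tau>\sigma$. Thus fewer than $r$ anchor rows map to data rows, and the same holds for columns.

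It follows that at most $\sigma+r$ anchor columns of $H$ map to non-anchor columns. A non-anchor row of $M_0$ has at most $2s$ ones in the anchor columns of $M_0$. An anchor row of $H$ mapped to such a row would therefore have at most $\sigma+r+2s$ ones in $S$, contradicting (6). So all anchor rows map to anchor rows, and likewise for columns.

The anchor part of $M_0$ is block diagonal, with one block $S$ for each mode. By connectivity, $S$ maps into the block of a single mode $(j,\nu)$. The maps are injective and increasing, so they identify $S$ with that block.

A non-anchor row of $H$ has a single 1 in the anchor columns, which specifies its tag. Its image must show the same pattern on the anchor columns of mode $(j,\nu)$. By the definition of $M_0$, the rows of $B_j$ therefore map to data rows with the correct marks, and selector row $a$ maps to an instance of itself in mode $(j,\nu)$. The same holds for columns.

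The diagonal 1s of the selector part force the chosen instances of selector row $a$ and selector column $a$ to have the same value $e_a$. The 1s between the selectors and $B_j$ force every row and column in the image of $B_j$ to have $\nu$-address $(e_1,\dots,e_D)$. So that image is local. ∎

### 4.3 Blowing up

Given a small $\varepsilon$, put $h=\lceil2\varepsilon^{-1+1/D}\rceil$. Then $b\le h+1$, and
$$\varepsilon\,b(h+1)=O(\varepsilon^{1/D^2})\to0\qquad\text{as }\varepsilon\to0.\tag{7}$$
Let $A=2sk$. The matrix $M_0$ has at most $Ab$ auxiliary rows and at most $Ab$ auxiliary columns.

Let $n$ be large. Replace each data row of weight $w$ by an interval of identical rows, of length between $wn/(4(h+1))$ and $wn/(2(h+1))$. This uses at most $n/2$ rows. Divide the remaining rows as equally as possible among the auxiliary rows, so that each becomes an interval of length at least $n/(4Ab)$. Do the same for the columns. Call the resulting $n\times n$ matrix $M$.

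**Few entries meet all copies.** A copy of $H$ in $M$ projects to an image of $H$ in $M_0$. By Lemma 9(2) and (B), the copy meets the blow-up of $Z$. This blow-up has at most $2^{-2^h}n$ entries in each row, and so at most $2^{-2^h}n^2$ entries in total. Each entry lies in at most $n^{2k-2}$ copies of $H$. Moreover,
$$2^{2^h}\ge\exp\exp(\varepsilon^{-1+1/D})\ge\exp\exp(\varepsilon^{-1+C/k})$$
for an absolute constant $C$.

**$M$ is far from $H$-free.** Let $M'$ differ from $M$ in fewer than $\varepsilon n^2$ entries. Choose one row and one column from each interval, uniformly and independently. The chosen submatrix of $M'$ has the shape of $M_0$. Call one of its data rows *spoiled* if its entry in some chosen auxiliary column was changed. Define spoiled data columns symmetrically.

A changed auxiliary × auxiliary entry is chosen with probability at most $(4Ab/n)^2$. So the expected number of such chosen entries is at most $16A^2b^2\varepsilon$.

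A changed entry between a data interval of weight $w$ and an auxiliary interval is chosen with probability at most $16Ab(h+1)/(wn^2)$, and it spoils weight $w$. So the expected total spoiled weight is at most $16Ab(h+1)\varepsilon$.

By (7), both expectations tend to $0$ with $\varepsilon$. For small $\varepsilon$, Markov's inequality gives a choice with no changed auxiliary × auxiliary entry and with spoiled weight at most $c_0$. Delete the spoiled rows and columns. By (C), the remaining data part contains a local copy of a member of $\mathcal B$. All remaining entries outside the data × data part are unchanged, so Lemma 9(1) extends this to a copy of $H$ in $M'$.

Thus $M$ is $\varepsilon$-far from $H$-free, which proves Theorem 2. ∎
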